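\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\LL}{\mathcal L}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\N}{\mathbf N}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\supp}{supp}

\title[Koszul coordinate rings of smooth toric varieties]{Koszul coordinate rings of smooth toric varieties: a bound independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By combining cellular resolutions with an additive argument in the Picard group, it is shown that a line bundle on a smooth projective toric variety of Picard number $\rho$ has a Koszul homogeneous coordinate ring as soon as its degree on every invariant curve is at least $2^{23}\rho^7$, whatever the dimension. For an arbitrary ample line bundle, the degrees of the generators and relations of the section ring are bounded by a polynomial in $\rho$ alone.
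\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a smooth projective toric variety of dimension $d\geq1$ over an arbitrary field $k$, and $\rho$ is its Picard number. For a line bundle $\LL$ on $X$ put
$$R(\LL):=\bigoplus_{j\geq0}\Gamma(X,\LL^{\otimes j}),$$
and let $\ell(\LL)$ be the least degree of $\LL$ on a torus invariant curve. An ample $\LL$ corresponds to a smooth lattice polytope with $d+\rho$ facets, and $\ell(\LL)$ is the lattice length of its shortest edge.

By Backelin's theorem [Ba], high powers of an ample line bundle give Koszul algebras. B\"ogvad [B\"o1] asserted that no power is needed on Schubert varieties and on smooth toric varieties. The toric assertion, which depends on [B\"o2], is today treated as an open conjecture (cf.\ [S, Conj.~13.19]). Even generation in degree one is open; this is Oda's problem [O].

The general bounds in the literature grow with the dimension. For ample $\LL$, the ring $R(\LL^{\otimes m})$ is generated in degree one if $m\geq d-1$ and is Koszul if $m\geq d$ ([EW], [BGT]; see [HSS] for higher syzygies). Gubeladze [G] proved that $R(\LL)$ is generated in degree one if $\ell(\LL)\geq4d(d+1)$, and this was halved in [HH]. Our first result removes the dimension. Put
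$$c(\rho):=2^{21}\rho^7 .$$

\begin{theorem}
If $\ell(\LL)\geq 3c(\rho)$, then $R(\LL)$ is a Koszul algebra. In particular, $R(\LL^{\otimes m})$ is Koszul for every ample $\LL$ and every $m\geq3c(\rho)$.
\end{theorem}

Without passing to a power we obtain the following.

\begin{theorem}
Let $\LL$ be any ample line bundle and $R=R(\LL)$. Then $\Tor^R_{ij}(k,k)=0$ for $j>6c(\rho)\,i$. In particular, $R$ has generators of degree at most $6c(\rho)$ and relations of degree at most $12c(\rho)$.
\end{theorem}

Under the hypothesis of Theorem 1, $\LL$ embeds $X$ as a projectively normal variety whose ideal is generated by quadrics. Moreover $\LL^{\otimes p}$ has property $N_p$, since the $p$-th Veronese subring of a Koszul algebra has it [BCR, \S1].

The bounds in terms of $d$ quoted above hold for singular toric varieties too. Ours cannot. The simplex with vertices $0,e_1,\dots,e_{d-1},(1,\dots,1,d-1)$ gives a variety of Picard number one, and its $m$-th multiple is not normal for any $m<d-1$ (cf.\ [EW]).

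The closest earlier results that are valid in all dimensions concern special fans. They are quadratic generation for $\rho=2$ [ES], projective normality for $\rho\leq3$ [R], and quadratic triangulations of smooth combinatorial products of simplices [CLL]. For projective normality when $d=3$, see [CL]. No classification of fans is used below.

The main step concerns Oda's question on the multiplication of sections.

\begin{theorem}
If $\ell(\LL)\geq c(\rho)$ and $\ell(\LL')\geq c(\rho)$, then
$$\Gamma(X,\LL)\otimes\Gamma(X,\LL')\to\Gamma(X,\LL\otimes\LL')$$
is surjective.
\end{theorem}

The criterion of [B\"o1] for the Koszul property involves all the products $X\times\dots\times X$. We replace it by one that involves only multiplication of two sections.

\begin{theorem}
Let $c>0$ be such that the conclusion of Theorem 3 holds on $X$ for any two line bundles with $\ell\geq c$. Let $\LL$ be ample, $R=R(\LL)$, and let $g$ be an integer with $g\,\ell(\LL)\geq2c+2\rho+1$. Then $\Tor^R_{ij}(k,k)=0$ for $j>(2g-1)i$.
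\end{theorem}

The idea of the proof of Theorem 3 is to treat the factorization of a monomial as a subset sum problem in the lattice $\Pic X$. The number of summands and their sizes are unbounded, but the rank is only $\rho$. After the largest summands have been distributed by hand, the others are small in a suitable norm, and linear programming solves the problem up to an error of norm $\rho$. Smoothness then gives two facts. The subset sums have density bounded below in terms of $\rho$ (Lemma 4.1), and they have no hidden periodicity (Lemma 4.2). A Fourier argument shows that they contain all lattice points of a ball, and this absorbs the error. (See Theorem 5.)

Several ingredients are borrowed. The complex in the proof of Theorem 4 is a cellular resolution [BS] with the ceiling labels of [HHL] and [CH]. Reduction modulo 2 in Lemma 4.1 is the device behind the finiteness theorem of Choi and Park [CP]. Growth of sumsets followed by Fourier analysis is a standard method in additive combinatorics; for results on dense subset sums under different hypotheses see [CFP] and [CHMZ].

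These results do not settle the conjecture of B\"ogvad, which asks for Theorem 1 with $3c(\rho)$ replaced by $1$. They improve on the bounds in terms of $d$ only when $d$ is large compared with $\rho$, and no attempt has been made to optimize $c(\rho)$. By Theorem 4, a positive answer to Oda's question for pairs of ample line bundles would reduce the bound in Theorem 1 to $2\rho+3$.

\section{Preliminaries}

\subsection{Torsion groups}
Let $R=\bigoplus_{j\geq0}R_j$ be a finitely generated commutative graded algebra with $R_0=k$, and let $R^+$ be its irrelevant ideal. For a graded module $M$ write $\Tor^R_{ij}(M,k)$ for the part of $\Tor^R_i(M,k)$ of internal degree $j$, and put
$$t_i(M):=\sup\{j:\Tor^R_{ij}(M,k)\neq0\}.$$
The algebra $R$ is \emph{Koszul} if $t_i(k)\leq i$ for all $i$. In general, minimal generators of $R$ have degree at most $t_1(k)$, minimal relations have degree at most $t_2(k)$, and $t_{i+1}(k)=t_i(R^+)$. The long exact sequences of $\Tor$ give the following standard lemma.

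\begin{lemma}
a) If $M$ has finite length and vanishes in degrees $>a$, then $t_i(M)\leq t_i(k)+a$.

b) Let $\dots\to C_1\to C_0\to M\to0$ be exact, and let $j>t_{i-m}(C_m)$ for $1\leq m\leq i$. Then $\Tor^R_{ij}(C_0,k)\to\Tor^R_{ij}(M,k)$ is surjective.
\end{lemma}

\subsection{The monomials of a homogeneous coordinate ring}
We refer to [CLS] for toric varieties. Let $\Lambda=\Pic X\cong\Z^\rho$, and let $a_1,\dots,a_n\in\Lambda$ be the classes of the invariant prime divisors. Define
$$A:\R^n\to\Lambda_\R,\quad Ay=\sum y_ia_i,\qquad P(\alpha):=\{y\in\R^n:y\geq0,\ Ay=\alpha\}.$$
Inequalities between vectors in $\R^n$ are taken coordinatewise. For classes in $\Lambda_\R$ we write $\alpha\succeq\beta$ if $\alpha-\beta$ is nef. The number $\ell(\alpha)$ is defined for real classes as it was for line bundles.

The Cox ring $S$ is the polynomial ring with monomials $\chi^y$, $y\in\N^n$, graded by $\deg\chi^y=Ay$. For $\alpha\in\Lambda$, the space of sections of the line bundle of class $\alpha$ is $S_\alpha$. Thus $S_\alpha\otimes S_\beta\to S_{\alpha+\beta}$ is surjective if and only if, for each $x\in\N^n$ with $Ax=\alpha+\beta$, there is $y\in\N^n$ with $y\leq x$ and $Ay=\alpha$.

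Call $B\subset\{1,\dots,n\}$ \emph{basic} if the rays not in $B$ span a maximal cone of the fan. Smoothness means that $(a_i)_{i\in B}$ is then a $\Z$-basis of $\Lambda$. Let $w_B(\alpha)$ be the unique vector supported in $B$ with $Aw_B(\alpha)=\alpha$. A class $\alpha$ is nef if and only if $w_B(\alpha)\geq0$ for all basic $B$, and then $P(\alpha)$ is the convex hull of these vectors.

If $\alpha$ is ample, then $w_B(\alpha)$ has support exactly $B$. Hence the support of every point of $P(\alpha)$ contains a basic set. In this case $P(\alpha)$ has the fan of $X$ as its normal fan, and the lattice lengths of its edges are the degrees of $\alpha$ on the invariant curves.

As $w_B$ is linear, $P(\alpha+\beta)=P(\alpha)+P(\beta)$ for nef $\alpha,\beta$. We use this in the following form:
\begin{equation}
\text{if $x\geq0$ and $0\preceq\alpha\preceq Ax$, then $\alpha=A\xi$ for a real $\xi$ with $0\leq\xi\leq x$.}
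\end{equation}

The next lemma is, for integral classes, due to Musta\c t\u a [M].

\begin{lemma}
If $\gamma\in\Lambda_\R$ and $\ell(\gamma)\geq1$, then $a_i\preceq\gamma$ for all $i$.
\end{lemma}

\begin{proof}
Take a vertex of $P(\gamma)$ at which $y_i$ has its least positive value. Some edge leads from it to a vertex with $y_i=0$. This edge has an integral direction and lattice length at least 1, so that value is at least 1. For $0\leq t<1$, the polytope $P(\gamma)\cap\{y_i\geq t\}=te_i+P(\gamma-ta_i)$ is therefore obtained by moving one facet without meeting a vertex. So $\gamma-ta_i$ is ample. Now let $t$ tend to 1.
\end{proof}

\begin{lemma}
Let $p\in\N^n$, let $0\leq\xi\leq p$, and let $G:\R^n\to\R^q$ be linear. There is $y\in\N^n$ with $y\leq p$ such that $G\xi-Gy$ is a sum of at most $q$ terms $f_i\,Ge_i$, with $0<f_i<1$ and $i\in\supp p$.
\end{lemma}

\begin{proof}
A vertex of the polytope $\{\xi':0\leq\xi'\leq p,\ G\xi'=G\xi\}$ has at most $q$ coordinates strictly between their bounds. Round it down.
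\end{proof}

\section{Cellular models for modules of sections}

In this section we prove Theorem 4. Let $\lambda$ be the class of $\LL$, and put $\ell=\ell(\lambda)$, $\gamma=\lambda/\ell$ and $e=2g-1$. Call $\beta\in\Lambda$ \emph{large} if $\ell(\beta)\geq c$; this holds whenever $\beta\succeq c\gamma$. Consider the graded $R$-modules
$$M(\beta):=\bigoplus_{j\geq0}S_{\beta+j\lambda}.$$

Fix a large $\beta$ and put $\theta=\beta+(c+\rho)\gamma$. The hyperplanes on which some coordinate is an integer cut $P(\theta)$ into a polyhedral complex. For a cell $F$ let $u_F=\lceil\xi\rceil\in\N^n$, where $\xi$ is any point in the relative interior of $F$. If $F'$ is a face of $F$, then $u_{F'}\leq u_F$. Put
$$C_F:=\bigoplus_{j\geq g}S_{\beta+j\lambda-Au_F},\qquad C_m:=\bigoplus_{\dim F=m}C_F,$$
where the $j$-th summand has degree $j$. The differential is the cellular boundary map, with the component $C_F\to C_{F'}$ multiplied by $\chi^{u_F-u_{F'}}$. Multiplication by the $\chi^{u_F}$ gives an augmentation $C_0\to M(\beta)_{\geq g}$.

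\begin{lemma}
a) The complex $\dots\to C_1\to C_0\to M(\beta)_{\geq g}\to0$ is exact.

b) If $\dim F=m\geq1$, then $\beta_F:=\beta+mg\lambda-Au_F$ is large.

c) If $F$ is a vertex, then $C_F\to M(\beta)$ factors through $R$ by maps of degree zero.
\end{lemma}

\begin{proof}
a) Give $\chi^y\in C_F$ the multidegree $y+u_F$. Let $x\in\N^n$ with $Ax=\beta+j\lambda$ and $j\geq g$. The part of multidegree $x$ is the augmented chain complex of the cells with $u_F\leq x$. Their union is the convex set $P(\theta)\cap\{\xi\leq x\}$. This set is nonempty by (1), because $Ax-\theta=(j\ell-c-\rho)\gamma$ is nef.

b) Let $\xi$ lie in the relative interior of $F$, and let $J$ be the set of its nonintegral coordinates. The cell is parallel to $\ker A\cap\R^J$, so $|J|\leq m+\rho$. Lemma 2.2 gives $Au_F\preceq\theta+(m+\rho)\gamma$. Hence
$$\beta_F\succeq\bigl(m(g\ell-1)-c-2\rho\bigr)\gamma\succeq c\gamma .$$

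c) Here $F=\{\xi\}$ and $|J|\leq\rho$. So $A\lfloor\xi\rfloor\succeq\theta-\rho\gamma=\beta+c\gamma$. Both $\beta$ and $A\lfloor\xi\rfloor-\beta$ are large. By the hypothesis of Theorem 4 there is $y\in\N^n$ with $y\leq\lfloor\xi\rfloor\leq u_F$ and $Ay=\beta$. Multiplication by $\chi^{u_F-y}$ maps $C_F$ to $R$, and multiplication by $\chi^y$ maps $R$ to $M(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem 4]
We prove by induction on $i$ that
\begin{align*}
&t_i(k)\leq ei, \tag{$\mathrm A_i$}\\
&t_i(M(\beta))\leq ei+g-1\quad\text{for all large }\beta. \tag{$\mathrm B_i$}
\end{align*}
Statement $(\mathrm A_0)$ is trivial. Assume $(\mathrm A_0),\dots,(\mathrm A_i)$ and $(\mathrm B_0),\dots,(\mathrm B_{i-1})$. Let $\beta$ be large and $j>ei+g-1$.

Let $F$ be a cell of dimension $m$, where $1\leq m\leq i$. The submodule $(C_F)_{\geq mg}$ is $M(\beta_F)$ with degrees raised by $mg$. The quotient has finite length and vanishes in degrees $\geq mg$. By Lemmas 3.1 b) and 2.1 a), and since $g\leq e$,
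$$t_{i-m}(C_F)\leq mg+e(i-m)+g-1\leq ei+g-1 .$$
Also $t_i(M(\beta)/M(\beta)_{\geq g})\leq ei+g-1$. Using Lemma 2.1 b) for the first map, we see that both maps in
$$\Tor^R_{ij}(C_0,k)\to\Tor^R_{ij}(M(\beta)_{\geq g},k)\to\Tor^R_{ij}(M(\beta),k)$$
are surjective. Their composite is zero by Lemma 3.1 c), since $j>0$ and so $\Tor^R_{ij}(R,k)=0$. This proves $(\mathrm B_i)$.

Finally, $R_{\geq g}$ is $M(g\lambda)$ with degrees raised by $g$, and $g\lambda$ is large. Hence $t_i(R_{\geq g})\leq ei+2g-1=e(i+1)$. As $t_i(R^+/R_{\geq g})\leq ei+g-1$, we get $t_{i+1}(k)=t_i(R^+)\leq e(i+1)$. This is $(\mathrm A_{i+1})$.
\end{proof}

\section{Factoring monomials}

\subsection{A criterion for a monomial to factor}
Put $K=2^{20}\rho^6$. The following result treats monomials all of whose variables have small degree compared with the two factors that are sought.

\begin{theorem}
Let $\alpha,\beta\in\Lambda$ be ample, and let $x\in\N^n$ satisfy $Ax=\alpha+\beta$. Suppose that the four classes $\alpha\pm Ka_i$, $\beta\pm Ka_i$ are nef for every $i\in\supp x$. Then there is $y\in\N^n$ with $y\leq x$ and $Ay=\alpha$.
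\end{theorem}

Its proof occupies this section. Put $\alpha_0=\alpha/K$, $\beta_0=\beta/K$, and
$$U:=\{\delta\in\Lambda_\R:\ \alpha_0\pm\delta\text{ and }\beta_0\pm\delta\text{ are nef}\}.$$
This is the unit ball of a norm $\|\cdot\|$, and $\|a_i\|\leq1$ for $i\in\supp x$. Let $\omega$ be the volume of $U$, normalized so that $\Lambda$ has covolume one. As $\supp x$ contains a basic set, $\Lambda$ has a basis in $U$. Tiling by the corresponding parallelepipeds shows that, for $r\geq\rho$ and any $\zeta\in\Lambda_\R$,
\begin{equation}
(r-\rho)^\rho\omega\leq|\Lambda\cap(\zeta+rU)|\leq(r+\rho)^\rho\omega .
\end{equation}

A \emph{packet of size $s$} is a pair $(p,T)$, where $p\in\N^n$ and $T$ is a nonempty subset of $\{Ay:y\in\N^n,\ y\leq p\}$, such that for some real $\sigma\geq0$
$$\sigma+\|Ap-\sigma(\alpha_0+\beta_0)\|+\max_{z\in T}\|z-\sigma\alpha_0\|\leq s .$$
The sum $(p+p',T+T')$ of packets of sizes $s$ and $s'$ is a packet of size $s+s'$.

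If $(p,T)$ has size $s\leq K$, then the definition of the norm gives
\begin{equation}
A(x-p)\succeq(K-s)(\alpha_0+\beta_0),\qquad 0\preceq\alpha-z\preceq A(x-p)\quad(z\in T).
\end{equation}
Indeed, write $Ap=\sigma(\alpha_0+\beta_0)+\eta$ and $z=\sigma\alpha_0+\eta'$. Then $\alpha-z=(K-\sigma)\alpha_0-\eta'$ and $A(x-p)-(\alpha-z)=(K-\sigma)\beta_0-\eta+\eta'$. Moreover $K+\rho\leq2K\leq2^{21\rho}$, so (2) gives
\begin{equation}
|T|\leq2^{21\rho^2}\omega .
\end{equation}

\subsection{Two kinds of packets}
In the next two lemmas, $x'\in\N^n$ is a vector with
\begin{equation}
x'\leq x,\qquad Ax'\succeq3\rho(\alpha_0+\beta_0).
\end{equation}
We shall use the Steinitz lemma in the form proved in [GS]: vectors of norm at most 1 with sum zero, in a normed space of dimension $\rho$, can be ordered so that all partial sums have norm at most $\rho$.

\begin{lemma}
There is a packet $(p,T)$ of size $9\rho^2$ with $p\leq x'$ and $|T|\geq2^{-\rho^2}\omega$.
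\end{lemma}

\begin{proof}
Call $i$ and $j$ \emph{congruent} if $a_i-a_j\in2\Lambda$. A basic set never contains two distinct congruent indices. Suppose that $B$ is basic and that $j\notin B$ is congruent to $i\in B$. In the polytope of an ample class, follow the edge at the vertex with support $B$ along which $y_j$ becomes positive. The support of its other end is a basic set $B\cup\{j\}\setminus\{l\}$, and necessarily $l=i$. The coefficient of $a_i$ in the expansion of $a_j$ in the basis $(a_l)_{l\in B}$ is therefore $\pm1$. It is positive, because $y_i$ decreases along the edge. Thus replacing an element of a basic set by a congruent one gives a basic set with the same determinant.

Let $V_1,\dots,V_s$ be the congruence classes in $\supp x'$, so that $s\leq2^\rho$. Put $\sigma=2^{-\rho}$ and
$$\nu_q=\sum_{i\in V_q}x'_i,\qquad b_q=\frac1{\nu_q}\sum_{i\in V_q}x'_ia_i .$$
The polytope $\{v\in\R^s:v\geq0,\ \sum v_qb_q=Ax'\}$ has dimension less than $s$ and contains $\nu$. By Carath\'eodory's theorem it has a vertex $v$ with $\sigma v\leq\nu$. This vertex has at most $\rho$ nonzero coordinates. Distributing each $v_q$ over $V_q$ in proportion to $x'$ gives a point of $P(Ax')$, whose support must contain a basic set. So $v$ has exactly $\rho$ nonzero coordinates, say the first $\rho$, and one transversal of $V_1,\dots,V_\rho$ is basic.

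By the first paragraph, all these transversals are basic and have the same determinant, which we may take to be $1$. Multilinearity of the determinant now gives two facts.
\begin{enumerate}
\item[(i)] If $b'_q$ is in the convex hull of $\{a_i:i\in V_q\}$ for $q=1,\dots,\rho$, then $\det(b'_1,\dots,b'_\rho)=1$.
\item[(ii)] A nef class has nonnegative coordinates in the basis $b_1,\dots,b_\rho$. Indeed, by Cramer's rule these are averages of its coordinates in the bases given by the transversals.
\end{enumerate}
Let $r_1,\dots,r_\rho$ be the coordinates of $\sigma(\alpha_0+\beta_0)$ in this basis. By (5) and (ii), $0\leq r_q\leq\sigma v_q\leq\nu_q$.

For each $q\leq\rho$ list the $a_i$, $i\in V_q$, with multiplicities $x'_i$. The vectors $a_i-b_q$ in this list have norm at most 2 and sum zero. By the Steinitz lemma the list can be ordered so that the sum $\pi_q(m)$ of its first $m$ terms satisfies $\|\pi_q(m)-mb_q\|\leq2\rho$ for all $m$. Let $p\leq x'$ count the first $\lfloor r_q\rfloor$ terms of each list. Then
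$$\|Ap-\sigma(\alpha_0+\beta_0)\|\leq\rho+2\rho^2 .$$

A class $\delta\in\sigma(\alpha_0+U)$ satisfies $0\preceq\delta\preceq\sigma(\alpha_0+\beta_0)$, so its $q$-th coordinate lies in $[0,r_q]$. Let $m_q$ be the integer part of this coordinate. As $\delta$ varies, let $T$ be the set of the resulting sums $\sum_q\pi_q(m_q)$. Each is of the form $Ay$ with $y\leq p$, and lies within $\sigma+\rho+2\rho^2$ of $\sigma\alpha_0$. Hence $(p,T)$ is a packet of size $9\rho^2$.

Since $\det(b_1,\dots,b_\rho)=1$, the number of tuples $(m_q)$ that occur is at least the volume $\sigma^\rho\omega$ of $\sigma U$. Different tuples give different sums. For the difference of two sums has the form $\sum(m_q-m'_q)b'_q$ with $b'_q$ as in (i), and these vectors are independent.
\end{proof}

For an element $u$ of $\R/\Z$, let $|u|$ be its distance from $0$. Put $\varepsilon=1/(80\rho)$.

\begin{lemma}
There is a packet $(p,T)$ of size $9\rho$ with $p\leq x'$ and the following property. If $\varphi:\Lambda\to\R/\Z$ is a homomorphism and $|\varphi(z-z')|\leq\varepsilon$ for all $z,z'\in T$, then
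$$|\varphi(\delta)|\leq\frac{\varepsilon\|\delta\|}{2\rho}\quad\text{for all }\delta\in\Lambda .$$
\end{lemma}

\begin{proof}
Put $\alpha_1=3\rho\alpha_0$ and $\beta_1=3\rho\beta_0$. These classes remain nef when a class of norm at most $3\rho$ is added. By (1), (5) and Lemma 2.3 there is $p\in\N^n$, $p\leq x'$, with
$$Ap=\alpha_1+\beta_1+\eta,\qquad\|\eta\|\leq\rho .$$
Let $T$ consist of all $Ay$ with $y\in\N^n$, $y\leq p$ and $\|Ay-\alpha_1\|\leq5\rho$. Consider also the convex set
$$Y:=\{\xi\in\R^n:0\leq\xi\leq p,\ \|A\xi-\alpha_1\|\leq3\rho\}.$$
Again by (1) and Lemma 2.3,
\begin{equation}
\text{if }\|\delta\|\leq2\rho,\text{ then }\|Ay-\alpha_1-\delta\|\leq\rho\text{ for some }y\in Y\cap\N^n .
\end{equation}
In particular $(p,T)$ is a packet of size $9\rho$.

Let $\varphi$ be as in the statement, and put $J=\supp p$. For $i\in J$, apply (1) and Lemma 2.3 to $p-e_i$. This gives $y\in\N^n$ with $y\leq p-e_i$ and $\|Ay-\alpha_1\|\leq\rho$. Both $Ay$ and $Ay+a_i$ lie in $T$. So $\varphi(a_i)$ is represented by a real number $\mu_i$ with $|\mu_i|\leq\varepsilon$. For $\xi$ supported in $J$ write $\mu(\xi)=\sum\mu_i\xi_i$.

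Fix $y_0\in Y\cap\N^n$ and let $\xi\in Y$. Lemma 2.3, applied to $G=(A,\mu)$, gives an integral $y$ with $0\leq y\leq p$, $Ay\in T$ and $|\mu(\xi)-\mu(y)|\leq(\rho+1)\varepsilon$. Hence $\mu(\xi)-\mu(y_0)$ is within $(\rho+2)\varepsilon<1/4$ of an integer. Since $Y$ is connected, this integer is always zero. Therefore
\begin{equation}
|\mu(\xi)-\mu(\xi')|<1/2\quad\text{for all }\xi,\xi'\in Y .
\end{equation}

We claim that there is a linear form $\tau$ on $\Lambda_\R$ with $\tau(a_i)=\mu_i$ for all $i\in J$. Suppose not. Then these equations are already inconsistent for $i$ in some subset $I\subset J$ with $|I|\leq\rho+1$. Put $e_I=\sum_{i\in I}e_i$. The class $\theta=A(p-e_I)$ is ample, because $\|\eta-Ae_I\|\leq3\rho$. So
$$p-e_I=\sum_B\kappa_Bw_B(\theta),\qquad\kappa_B>0,\quad\sum_B\kappa_B=1,$$
where $B$ runs over certain basic subsets of $J$.

For each such $B$ let $\tau_B$ be the linear form with $\tau_B(a_l)=\mu_l$ for $l\in B$. As these $a_l$ form a $\Z$-basis, $\tau_B$ reduces to $\varphi$ on $\Lambda$. So all the numbers $\mu_i-\tau_B(a_i)$, $i\in J$, are integers. Choose $i(B)\in I$ for which this integer is not zero, and call it $d_B$. For any choice of numbers $s_B\in\{0,1\}$ put
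$$\xi=\sum_B\kappa_B\Bigl(s_Be_{i(B)}+w_B\bigl(\alpha_1-s_Ba_{i(B)}\bigr)\Bigr).$$
Then $\xi\geq0$ and $A\xi=\alpha_1$. Also
$$p-\xi=\sum_B\kappa_B\Bigl(e_I-s_Be_{i(B)}+w_B\bigl(\beta_1+\eta-A(e_I-s_Be_{i(B)})\bigr)\Bigr)\geq0,$$
since $w_B$ is applied to a nef class. Thus $\xi\in Y$. But
$$\mu(\xi)=\sum_B\kappa_B\tau_B(\alpha_1)+\sum_B\kappa_Bs_Bd_B,$$
and the largest and smallest of these values differ by $\sum\kappa_B|d_B|\geq1$. This contradicts (7) and proves the claim.

Since $J$ contains a basic set, $\tau$ reduces to $\varphi$ on $\Lambda$. Let $\|\tau\|$ be its dual norm, and choose $\delta$ of norm $2\rho$ with $\tau(\delta)=2\rho\|\tau\|$. Let $y_+$ and $y_-$ be given by (6) for $\delta$ and $-\delta$. Then
$$\mu(y_+)-\mu(y_-)=\tau(Ay_+-Ay_-)\geq2\rho\|\tau\| .$$
The left side is within $\varepsilon$ of an integer and is less than $1/2$, so it is at most $\varepsilon$. Hence $\|\tau\|\leq\varepsilon/(2\rho)$.
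\end{proof}

\subsection{Filling a ball}
We now prove Theorem 5. Put
$$h=22\rho^2,\qquad N=h/\varepsilon=1760\rho^3,\qquad r=6\rho^2,\qquad D=\Lambda\cap rU .$$
Remove from $x$, one packet at a time, $2h$ groups of packets. Each group consists of one packet as in Lemma 4.1 and $N$ packets as in Lemma 4.2. Their total size is
$$2h(9\rho^2+9\rho N)\leq700000\rho^6\leq K-3\rho .$$
So by (3), the remaining vector satisfies (5) at every stage, and the construction can be carried out. Moreover, (3) and (4) apply to any sum of distinct packets among these.

For a finite nonempty $T\subset\Lambda$ and a homomorphism $\varphi:\Lambda\to\R/\Z$, put
$$\widehat T(\varphi)=\frac1{|T|}\sum_{z\in T}\mathbf e(\varphi(z)),\qquad\text{where }\mathbf e(u)=\exp(2\pi\sqrt{-1}\,u).$$
Recall that $4|u|\leq|1-\mathbf e(u)|\leq2\pi|u|$.

\subsubsection*{First step}
\emph{Each group has a partial sum $(p,T)$ with $|T|\geq2^{-\rho^2}\omega$ and the property that}
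\begin{equation}
|\widehat T(\varphi)|>1/2\quad\Longrightarrow\quad|1-\mathbf e(\varphi(\delta))|\leq1/4\ \text{ for all }\delta\in D .
\end{equation}

Let $T_0,T_1,\dots,T_N$ be the sets of the group, where $T_0$ comes from Lemma 4.1. By (4), $|T_0+\dots+T_N|\leq2^h|T_0|$. On the other hand $(1+\varepsilon)^N\geq2^{\varepsilon N}=2^h$. So for some $j\geq1$, the set $T=T_0+\dots+T_{j-1}$ satisfies
$$|T+T_j|\leq(1+\varepsilon)|T| .$$
For $z,z'\in T_j$, the sets $T+z$ and $T+z'$ then have symmetric difference of cardinality at most $2\varepsilon|T|$. Consequently
$$|\widehat T(\varphi)|\,\bigl|1-\mathbf e(\varphi(z-z'))\bigr|\leq2\varepsilon .$$
If $|\widehat T(\varphi)|>1/2$, it follows that $|\varphi(z-z')|\leq\varepsilon$ for all $z,z'\in T_j$. Lemma 4.2 gives $|\varphi(\delta)|\leq3\rho\varepsilon=3/80$ for $\delta\in D$. This proves (8), as $2\pi\cdot3/80<1/4$.

\subsubsection*{Second step}
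\emph{Let $(q,Z)$ be the sum of the packets obtained in the first step from $h$ of the groups. Then there is $z\in Z$ such that}
\begin{equation}
|\{\delta\in D:z+\delta\notin Z\}|\leq|D|/8 .
\end{equation}

Let $T^{(1)},\dots,T^{(h)}$ be the sets in question, and let $f$ be the convolution of the uniform probability distributions on them. The support of $f$ is $Z$. By the Cauchy--Schwarz inequality and (4),
$$\|f\|_2^2\geq1/|Z|\geq2^{-h}/|T^{(1)}| .$$
For $\delta\in D$, Parseval's identity gives
$$\sum_{z\in\Lambda}\bigl(f(z+\delta)-f(z)\bigr)^2=\int|1-\mathbf e(\varphi(\delta))|^2\prod_{l=1}^h\bigl|\widehat{T^{(l)}}(\varphi)\bigr|^2\,d\varphi,$$
where $d\varphi$ is the Haar probability measure. The region where $|1-\mathbf e(\varphi(\delta))|\leq1/4$ contributes at most $\|f\|_2^2/16$. Outside it, (8) shows that $|\widehat{T^{(l)}}|\leq1/2$ for every $l$. So the rest contributes at most
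$$4\cdot4^{1-h}\int\bigl|\widehat{T^{(1)}}\bigr|^2\,d\varphi=\frac{4^{2-h}}{|T^{(1)}|}\leq2^{4-h}\|f\|_2^2\leq\frac{\|f\|_2^2}{16}.$$
Therefore
$$\sum_{z\in Z,\ z+\delta\notin Z}f(z)^2\leq\frac18\sum_{z\in Z}f(z)^2 .$$
Summing over $\delta\in D$ shows that (9) holds for some $z\in Z$.

\subsubsection*{Last step}
Apply the second step to the first $h$ groups and to the last $h$ groups. We obtain packets $(q,Z)$ and $(q',Z')$ with $q+q'\leq x$, and points $z\in Z$, $z'\in Z'$ as in (9). By (3),
$$0\preceq\alpha-z-z'\preceq A(x-q-q').$$
By (1) and Lemma 2.3 there is $y_1\in\N^n$ with $y_1\leq x-q-q'$ such that the lattice vector
$$\delta:=\alpha-z-z'-Ay_1$$
has norm at most $\rho$.

Let $D'=\Lambda\cap(r-\rho)U$. By (2),
$$\frac{|D'|}{|D|}\geq\Bigl(\frac{r-2\rho}{r+\rho}\Bigr)^\rho\geq1-\frac{3\rho^2}{r}=\frac12 .$$
For $b\in D'$, both $b$ and $\delta-b$ lie in $D$. By (9), at most $|D|/4$ elements $b\in D'$ have $z+b\notin Z$ or $z'+\delta-b\notin Z'$. So some $b$ has neither property, and $z+z'+\delta\in Z+Z'$. This means that $z+z'+\delta=Ay_2$ for some $y_2\in\N^n$ with $y_2\leq q+q'$. The vector $y=y_1+y_2$ satisfies $y\leq x$ and $Ay=\alpha$. Theorem 5 is proved. \qed

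\section{Remaining proofs}

We first deduce Theorem 3 from Theorem 5. Write $c=c(\rho)=2K\rho$. Let $\alpha,\beta\in\Lambda$ satisfy $\ell(\alpha),\ell(\beta)\geq c$, and let $x\in\N^n$ with $Ax=\alpha+\beta$. Regard $x$ as a list in which the index $i$ occurs $x_i$ times. Put $\gamma=\alpha/c$. By Lemma 2.2 the classes $\gamma_i:=\gamma-a_i$ are nef.

Choose entries of the list whose classes $\gamma_i$ form a basis of the span of all the $\gamma_i$ in the list, and do this so that the absolute value of the determinant is maximal. At most $\rho$ entries are chosen, and none if the span is zero. Let $\eta_1$ be the sum of their classes $\gamma_i$. By Cramer's rule, every $\gamma_i$ in the list is a combination of the chosen ones with coefficients in $[-1,1]$. As the chosen classes are nef, $\gamma_i\preceq\eta_1$.

Remove the chosen entries and repeat the operation, $K$ times in all. This gives nef classes $\eta_1,\dots,\eta_K$. Let $u\leq x$ count the entries removed; there are at most $K\rho$ of them. Then
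$$\alpha':=\alpha-Au\succeq(c-K\rho)\gamma+\eta_1+\dots+\eta_K .$$
Thus $\alpha'$ is ample, and $\alpha'\succeq K(\gamma+\gamma_i)$ for every $i\in\supp(x-u)$. Since
$$\gamma+\gamma_i+a_i=2\gamma,\qquad\gamma+\gamma_i-a_i=2\gamma_i,$$
the classes $\alpha'\pm Ka_i$ are nef for these $i$.

Apply the same procedure to the list $x-u$, with $\beta/c$ in place of $\gamma$. It gives $u'\leq x-u$ such that $\beta':=\beta-Au'$ is ample and $\beta'\pm Ka_i$ is nef for every $i\in\supp(x-u-u')$. Now $A(x-u-u')=\alpha'+\beta'$. By Theorem 5 there is $y\in\N^n$ with $y\leq x-u-u'$ and $Ay=\alpha'$. Then $y+u\leq x$ and $A(y+u)=\alpha$. This proves Theorem 3.

Hence Theorem 4 applies with $c=c(\rho)$, and $2c+2\rho+1\leq3c$. If $\ell(\LL)\geq3c$, we may take $g=1$. Then $t_i(k)\leq i$ for all $i$, which is Theorem 1. If $\LL$ is merely ample, then $\ell(\LL)\geq1$ and we may take $g=3c$. This gives Theorem 2.

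\end{document}
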